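\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newenvironment{poc}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\wt}{\operatorname{wt}}

\title{A power saving in a problem of Erd\H{o}s and Newman\\ on additive bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1977, Erd\H{o}s and Newman studied the least size of a set \(B\) such that \(B+B\) contains the first \(n\) squares. They proved that it lies between \(n^{2/3-o(1)}\) and \(O(n/\log^{M}n)\) for every \(M\), and neither exponent has been improved since. Alon, Bukh and Sudakov predicted that the answer is \(n^{1-o(1)}\), both for squares and for higher powers.

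We show that this prediction is false for squares: there is an explicit set \(B\) of \(O(n^{10/11})\) nonnegative integers with
\(
    \{1,4,\dots,n^{2}\}\subseteq B+B.
\)
We also prove that, for every \(d\), the first \(n\) \(d\)-th powers have a basis of order \(\lfloor\log_2 d\rfloor+2\) and size \(O(n^{1-c})\), where \(c=c(d)>0\). Both proofs are elementary. They read the digits of an integer as coordinates of an incidence in a configuration of points and lines.
\end{abstract}

\section{Introduction}

A set \(B\) is a \emph{\(k\)-basis}, or a \emph{basis of order \(k\)}, for a set \(A\) if every element of \(A\) is a sum of \(k\) elements of \(B\), with repetitions allowed. Erd\H{o}s and Newman~\cite{EN} began the study of the smallest \(2\)-basis of a given finite set of integers. Much is now known about typical and extremal sets~\cite{ABS,EN}. The effect of taking \(B\) in \(\N=\{0,1,2,\dots\}\), in \(\Z\) or in \(\mathbb{Q}\) was studied by Bukh, van Hintum and Keevash~\cite{BHK}, and Xu~\cite{Xu} recently settled the comparison between \(\Z\) and \(\mathbb{Q}\) for \(2\)-bases.

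Far less is known about specific sets. The standard test case is
\[
    S_d(n)=\{1^{d},2^{d},\dots,n^{d}\}.
\]
Erd\H{o}s and Newman~\cite{EN} proved that every \(2\)-basis of \(S_2(n)\) has at least \(n^{2/3-o(1)}\) elements, and they constructed one of size \(O(n/\log^{M}n)\) for every fixed \(M\). Working with a modulus that has few quadratic residues gives \(n^{1-c/\log\log n}\); see Enge, Hart and Johansson~\cite[Section~5]{EHJ}, who use such moduli to evaluate theta series. Wooley~\cite[Problem~2.8]{AIM} asked about higher powers. Alon, Bukh and Sudakov~\cite{ABS} proved a lower bound whose exponent tends to \(3/4\) as \(d\to\infty\). They considered it likely that, for all \(d\ge 2\) and \(\varepsilon>0\), every \(2\)-basis of \(S_d(n)\) has size \(\Omega(n^{1-\varepsilon})\). The problem is recorded as open in~\cite{BHK}.

Our main theorem shows that the squares have much smaller bases than predicted.

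\begin{theorem}\label{thm:squares}
There is an absolute constant \(C\) such that, for every \(n\ge 1\), some set \(B\subseteq\N\) satisfies
\[
    \{1^{2},2^{2},\dots,n^{2}\}\subseteq B+B
    \qquad\text{and}\qquad
    |B|\le Cn^{10/11}.
\]
\end{theorem}

The basis is explicit. Since it lies in \(\N\), the bound holds in all three domains mentioned above.

Theorem~\ref{thm:squares} also applies to two computational questions. An \emph{addition chain} is a finite set of positive integers that contains \(1\) and in which every other element is a sum of two smaller elements, possibly equal. Dobkin and Lipton~\cite{DL} showed that the smallest addition chain containing \(S_2(n)\) has between \(n+n^{2/3-o(1)}\) and \(n+O(n/\sqrt{\log n})\) elements. Enge, Hart and Johansson~\cite{EHJ} showed that the first \(n\) terms of a theta series can be summed with \(n^{1-c/\log\log n}\) multiplications. We obtain a power saving in both upper bounds.

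\begin{cor}\label{cor:chains}
The set \(S_2(n)\) is contained in an addition chain with \(n+O(n^{10/11})\) elements. Moreover, in any commutative ring, the sum \(q+q^{4}+\dots+q^{n^{2}}\) can be computed from \(q\) using additions and \(O(n^{10/11})\) multiplications.
\end{cor}

For higher powers, we ask which order \(k\) permits a basis of size \(n^{1-c}\). Order \(d+1\) is easy. Write \(z\le n\) with \(d+1\) digits and expand \(z^{d}\). Each monomial omits a digit, so \(z^{d}\) is a sum of \(d+1\) terms that take \(O(n^{d/(d+1)})\) values each. This device is familiar from communication complexity; see, for example,~\cite{BGKL}. For \(k\le d\), on the other hand, the counting argument of~\cite{EN} shows that almost every \(n\)-element subset of \(\{1,\dots,n^{d}\}\) needs \(n^{1-o(1)}\) elements in any \(k\)-basis in \(\N\). Our second theorem shows that logarithmic order suffices for the \(d\)-th powers.

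\begin{theorem}\label{thm:powers}
Let \(d\ge 1\) and \(k=\lfloor\log_2 d\rfloor+2\). There are constants \(c,C>0\), depending only on \(d\), with the following property. For every polynomial \(f\in\Z[T]\) of degree at most \(d\) and every \(n\ge 1\), the set \(\{f(1),\dots,f(n)\}\) has a \(k\)-basis \(B\subseteq\Z\) with
\(
    |B|\le Cn^{1-c}.
\)
For \(f(T)=T^{d}\), one may take \(B\subseteq\N\).
\end{theorem}

We make no attempt to optimize \(c\), which our proof makes very small. We do not determine the true exponent for squares, which now lies between \(2/3\) and \(10/11\). The prediction of~\cite{ABS} for \(2\)-bases remains open when \(d\ge 3\).

The proof of Theorem~\ref{thm:squares} uses the lines in \(\Z^{4}\) with directions \((1,x,x^{2},x^{3})\). This is an integer version of a configuration that Wenger~\cite{Wenger} used to construct graphs without short even cycles. We assign an incident point--line pair to each integer \(0\le z<K^{11}\), using only \(O(K^{10})\) points and lines in total. The key step is to arrange the digits of \(z\) so that \(z^{2}\) is a function of the point plus a function of the line. Theorem~\ref{thm:powers} iterates the same change of coordinates.

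\section{Proof of Theorem~\ref{thm:squares}}

We first reduce to bases in \(\Z\). For a general set, passing from \(\Z\) to \(\N\) can cost a logarithmic factor even when \(k=2\)~\cite{BHK}. For powers it costs only a constant.

\begin{lemma}\label{lem:signs}
Fix integers \(d,k\ge 1\) and reals \(C,\theta>0\). Suppose that, for every \(n\ge 1\), the set \(S_d(n)\) has a \(k\)-basis in \(\Z\) of size at most \(Cn^{\theta}\). Then \(S_d(n)\) has a \(k\)-basis in \(\N\) of size \(O(n^{\theta})\), where the implied constant depends only on \(d,k,C,\theta\).
\end{lemma}

\begin{proof}
Let \(N\ge 1\), and let \(B\subseteq\Z\) be a \(k\)-basis of \(S_d(N)\) with \(|B|\le CN^{\theta}\). Put \(L=\lceil (N/2)^{d}/k\rceil\) and
\[
    B_N=\{r\in\Z: 0\le r\le N^{d},\ r\equiv b \pmod L \text{ for some } b\in B\}.
\]
Then \(|B_N|\le (N^{d}/L+1)|B|\le (2^{d}k+1)CN^{\theta}\).

Suppose that \(N/2<z\le N\), and write \(z^{d}=b_1+\dots+b_k\) with \(b_i\in B\). For \(i<k\), let \(r_i\in\{0,\dots,L-1\}\) be the residue of \(b_i\) modulo \(L\), and put \(r_k=z^{d}-r_1-\dots-r_{k-1}\). Since \(k(L-1)<(N/2)^{d}<z^{d}\), all of \(r_1,\dots,r_k\) lie in \([0,N^{d}]\). Also \(r_k\equiv b_k\pmod L\). Hence \(z^{d}\) is a sum of \(k\) elements of \(B_N\).

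The union of the sets \(B_N\) over the powers of two \(N=1,2,4,\dots\) with \(N<2n\) is therefore a \(k\)-basis of \(S_d(n)\). Summing a geometric series bounds its size by \(O(n^{\theta})\).
\end{proof}

Fix an integer \(K\ge 1\). We shall construct a set of at most \(34K^{10}\) integers whose sumset contains \(z^{2}\) for all \(0\le z<K^{11}\). Every such \(z\) has a unique expansion
\begin{equation}\label{eq:digits}
    z=w_0+K^{3}x+K^{4}m_0+K^{5}w_1+K^{9}m_1
\end{equation}
with integer digits
\begin{equation}\label{eq:ranges}
    0\le w_0<K^{3},\quad 0\le x<K,\quad 0\le m_0<K,\quad 0\le w_1<K^{4},\quad 0\le m_1<K^{2}.
\end{equation}
Define integers \(m_2\), \(m_3\) and \(b\) by
\begin{equation}\label{eq:moments}
    w_0=m_2-2xm_1+x^{2}m_0,\qquad
    w_1=m_3-2xm_2+x^{2}m_1,\qquad
    b=m_1-xm_0,
\end{equation}
and put
\[
    p(z)=(m_0,m_1,m_2,m_3),\qquad \ell(z)=(x,b,w_0,w_1).
\]
Adding a multiple of \((1,x,x^{2},x^{3})\) to \(p(z)\) does not change the right-hand sides in~\eqref{eq:moments}. Thus \(\ell(z)\) records the line through the point \(p(z)\) in that direction.

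\begin{claim}\label{claim:count}
As \(z\) ranges over \(\{0,\dots,K^{11}-1\}\), the point \(p(z)\) takes at most \(32K^{10}\) values and the line \(\ell(z)\) takes at most \(2K^{10}\) values.
\end{claim}

\begin{poc}
Solving~\eqref{eq:moments} gives
\[
    m_2=w_0+2xm_1-x^{2}m_0,\qquad
    m_3=w_1+2xw_0+3x^{2}m_1-2x^{3}m_0.
\]
By~\eqref{eq:ranges}, we have
\[
    -K^{3}<m_2<3K^{3},\qquad -2K^{4}<m_3<6K^{4},\qquad -K^{2}<b<K^{2}.
\]
So there are at most \(K\cdot K^{2}\cdot 4K^{3}\cdot 8K^{4}=32K^{10}\) points and at most \(K\cdot 2K^{2}\cdot K^{3}\cdot K^{4}=2K^{10}\) lines.
\end{poc}

\begin{claim}\label{claim:split}
There are functions \(P,Q:\Z^{4}\to\Z\), depending only on \(K\), such that
\[
    z^{2}=P(p(z))+Q(\ell(z))\qquad\text{for all } 0\le z<K^{11}.
\]
\end{claim}

\begin{poc}
Put
\[
    M_0=m_0+K^{5}m_1,\qquad M_1=m_1+K^{5}m_2,\qquad M_2=m_2+K^{5}m_3.
\]
These three integers depend only on \(p(z)\). Next put
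\[
    h=M_1-xM_0,\qquad s=M_2-2xM_1+x^{2}M_0.
\]
By~\eqref{eq:moments}, we have \(m_2-xm_1=w_0+xb\), and consequently
\[
    h=b+K^{5}(w_0+xb),\qquad s=w_0+K^{5}w_1.
\]
Hence \(h\), \(s\) and \(x\) depend only on \(\ell(z)\). In this notation, \eqref{eq:digits} becomes
\begin{equation}\label{eq:linear}
    z=K^{4}M_0+(s+K^{3}x),
\end{equation}
which is a function of the point plus a function of the line.

It remains to split the cross term in the square of~\eqref{eq:linear}. The definitions of \(h\) and \(s\) give
\[
    M_0x=M_1-h,\qquad M_0s=(M_0M_2-M_1^{2})+h^{2}.
\]
Substituting these two identities, we obtain
\[
    z^{2}
    =\Bigl[K^{8}M_0^{2}+2K^{4}\bigl(M_0M_2-M_1^{2}+K^{3}M_1\bigr)\Bigr]
    +\Bigl[(s+K^{3}x)^{2}+2K^{4}\bigl(h^{2}-K^{3}h\bigr)\Bigr].
\]
The first bracket is an integer polynomial in the coordinates of \(p(z)\), and we take it as \(P\). The second is an integer polynomial in the coordinates of \(\ell(z)\), and we take it as \(Q\).
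\end{poc}

Given \(n\), choose \(K=\lfloor n^{1/11}\rfloor+1\), so that \(n<K^{11}\) and \(K\le 2n^{1/11}\). By Claims~\ref{claim:count} and~\ref{claim:split}, the set
\[
    \{P(p(z)):0\le z<K^{11}\}\cup\{Q(\ell(z)):0\le z<K^{11}\}
\]
is a \(2\)-basis of \(S_2(n)\) in \(\Z\) with at most \(34K^{10}=O(n^{10/11})\) elements. Lemma~\ref{lem:signs} now gives Theorem~\ref{thm:squares}. \qed

\medskip

By~\eqref{eq:linear}, the same argument gives a \(2\)-basis in \(\Z\) of size \(O(n^{10/11})\) for the first \(n\) values of any quadratic polynomial with integer coefficients.

\begin{proof}[Proof of Corollary~\ref{cor:chains}]
Let \(B\) be given by Theorem~\ref{thm:squares}, and discard its elements larger than \(n^{2}\). Put \(L=\lfloor n^{2/3}\rfloor+1\). The numbers \(jL^{i}\) with \(1\le j\le L\) and \(0\le i\le 2\) form an addition chain. Since \(L^{3}>n^{2}\), every positive element of \(B\) is a sum of at most three of them. Thus \(B\setminus\{0\}\) lies in an addition chain \(\mathcal A\) with at most \(3L+2|B|=O(n^{10/11})\) elements. Then \(\mathcal A\cup S_2(n)\) is also an addition chain, which proves the first statement.

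For the second, compute \(q^{a}\) for all \(a\in\mathcal A\), at a cost of at most one multiplication each. Fix a representation \(z^{2}=b_z+b_z'\) with \(b_z,b_z'\in B\) for each \(1\le z\le n\). Then
\[
    \sum_{z=1}^{n}q^{z^{2}}=\sum_{b\in B}q^{b}\sum_{z:\,b_z=b}q^{b_z'},
\]
and the right-hand side needs at most \(|B|\) further multiplications.
\end{proof}

\section{Proof of Theorem~\ref{thm:powers}}

We begin by isolating the counting principle behind Claim~\ref{claim:count}. Let \(Y\) be a finite set of variables, each with a positive integer weight \(\wt(y)\), and let \(W(Y)\) be the sum of the weights. The weight of a monomial is the sum of the weights of its variables, counted with multiplicity. A polynomial is \emph{homogeneous} of weight \(w\) if all its monomials have weight \(w\). The word \emph{degree} always refers to the ordinary, unweighted degree.

All subrings below contain \(1\). Call a subring of \(\Z[Y]\) \emph{thin} if it is generated by a finite, possibly empty, family of homogeneous polynomials whose weights sum to at most \(W(Y)-1\). For an integer \(K\ge 1\), let
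\[
    \Omega_K=\prod_{y\in Y}\{0,1,\dots,K^{\wt(y)}-1\},
\]
so that \(|\Omega_K|=K^{W(Y)}\).

\begin{claim}\label{claim:thin}
For every thin subring \(R\subseteq\Z[Y]\), there is a constant \(C_R\) such that, for all \(K\ge 1\), every \(F\in R\) takes at most \(C_RK^{W(Y)-1}\) values on \(\Omega_K\).
\end{claim}

\begin{poc}
Let \(g\) be a generator of weight \(w\), and let \(\|g\|\) be the sum of the absolute values of its coefficients. On \(\Omega_K\) we have \(|g|\le\|g\|K^{w}\), so \(g\) takes at most \((2\|g\|+1)K^{w}\) values. The values of the generators determine the value of \(F\). Multiplying these bounds proves the claim.
\end{poc}

In the easy argument from the introduction, each summand accounts for the monomials that omit one particular digit. The next lemma lets \(k\) summands account for \(2^{k-1}\) disjoint groups of digits.

\begin{lemma}\label{lem:doubling}
For all integers \(k,D\ge 1\), there are a finite set \(Y\) of weighted variables, pairwise disjoint subsets \(Y_1,\dots,Y_{2^{k-1}}\) of \(Y\), and thin subrings \(R_1,\dots,R_k\) of \(\Z[Y]\) with the following property. If \(F\in\Z[Y]\) has degree at most \(D\) and, for some \(j\), involves no variable of \(Y_j\), then
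\(
    F\in R_1+\dots+R_k.
\)
\end{lemma}

\begin{proof}
We use induction on \(k\), for all \(D\) at once. For \(k=1\), take \(Y=Y_1=\{y\}\) with \(\wt(y)=1\), and \(R_1=\Z\).

To pass from \(k\) to \(k+1\), fix \(D\) and put \(r=2^{k-1}\). Let \(Y\), \(Y_1,\dots,Y_r\) and \(R_1,\dots,R_k\) be given by the induction hypothesis with \(D^{2}\) in place of \(D\). For \(1\le j\le r\), let \(\mathcal M_j\) be the set of monomials in the variables of \(Y_j\) whose degree is between \(1\) and \(D\). These sets are pairwise disjoint, and we write \(\mathcal M\) for their union.

Introduce a new variable \(x\) of weight \(1\). For each \(v\in\mathcal M\) and \(1\le e\le D\), introduce a new variable \(b_{v,e}\) of weight \(\wt(v)+e\). Let \(Y'\) consist of \(Y\) and the new variables. Let \(\Lambda\) be the polynomial ring over \(\Z\) in the new variables alone, so that \(\Z[Y']=\Lambda[Y]\). Keep the sets \(Y_1,\dots,Y_r\), and add the sets
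\[
    Y_{r+j}=\{b_{v,e}:v\in\mathcal M_j,\ 1\le e\le D\}\qquad(1\le j\le r).
\]
We now have \(2^{k}\) pairwise disjoint subsets of \(Y'\).

For \(v\in\mathcal M\), define polynomials \(m_{v,e}\in\Z[Y']\) by
\begin{equation}\label{eq:recursion}
    m_{v,0}=v,\qquad m_{v,e}=x\,m_{v,e-1}+b_{v,e}\quad(1\le e\le D).
\end{equation}
By induction on \(e\), the polynomial \(m_{v,e}\) is homogeneous of weight \(\wt(v)+e\), and
\begin{equation}\label{eq:congruence}
    m_{v,e}-x^{e}v\in\Lambda\qquad(0\le e\le D).
\end{equation}

For \(1\le i\le k\), let \(R_i'\) be the subring of \(\Z[Y']\) generated by \(R_i\) and the new variables. Its generators have total weight at most
\[
    (W(Y)-1)+(W(Y')-W(Y))=W(Y')-1,
\]
so it is thin. Let \(R_{k+1}'\) be the subring generated by the variables of \(Y\) and the polynomials \(m_{v,e}\) with \(v\in\mathcal M\) and \(1\le e\le D\). Each \(m_{v,e}\) has the same weight as \(b_{v,e}\), and \(x\) is not among the generators. Their total weight is therefore \(W(Y')-1\), and \(R_{k+1}'\) is thin as well.

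\begin{claim}\label{claim:old}
Let \(1\le j\le r\). Suppose that \(G\in\Z[Y']\) involves no variable of \(Y_j\) and has degree at most \(D^{2}\) in the variables of \(Y\). Then \(G\in R_1'+\dots+R_k'\).
\end{claim}

\begin{poc}
The polynomial \(G\) is a \(\Lambda\)-linear combination of monomials in the variables of \(Y\setminus Y_j\), each of degree at most \(D^{2}\). By the induction hypothesis, each of these monomials lies in \(R_1+\dots+R_k\). Since \(\Lambda R_i\subseteq R_i'\) for every \(i\), the claim follows.
\end{poc}

Claim~\ref{claim:old} gives the required property for the sets \(Y_1,\dots,Y_r\). We now verify it for the new sets.

\begin{claim}\label{claim:new}
Let \(1\le j\le r\). Suppose that \(F\in\Z[Y']\) involves no variable of \(Y_{r+j}\) and has degree at most \(D\). Then \(F\in R_1'+\dots+R_{k+1}'\).
\end{claim}

\begin{poc}
We may assume that \(F\) is a monomial. Write
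\[
    F=x^{e_0}\,v\,u\prod_{i=1}^{t}b_{v_i,e_i},
\]
where \(v\) is a monomial in the variables of \(Y_j\), \(u\) is a monomial in the variables of \(Y\setminus Y_j\), each \(v_i\) lies in \(\mathcal M\setminus\mathcal M_j\), and
\[
    e_0+\deg v+\deg u+t\le D.
\]
Use~\eqref{eq:recursion} to replace each \(b_{v_i,e_i}\) by \(m_{v_i,e_i}-x\,m_{v_i,e_i-1}\), and expand. This writes \(F\) as a sum of terms \(\pm x^{e}vG\), where \(0\le e\le e_0+t\le D\) and
\[
    G=u\prod_{i=1}^{t}m_{v_i,l_i}\qquad\text{with } 0\le l_i\le D.
\]
It suffices to treat one such term.

By its definition, \(G\) lies in \(R_{k+1}'\). By~\eqref{eq:congruence}, it involves no variable of \(Y_j\), and its degree in the variables of \(Y\) is at most \(\deg u+tD\le D^{2}\). Claim~\ref{claim:old} therefore shows that
\begin{equation}\label{eq:multiples}
    \lambda G\in R_1'+\dots+R_k'\qquad\text{for every }\lambda\in\Lambda.
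\end{equation}
If \(v=1\), we apply~\eqref{eq:multiples} with \(\lambda=x^{e}\). Otherwise \(v\in\mathcal M_j\), and we write
\[
    x^{e}vG=m_{v,e}G-(m_{v,e}-x^{e}v)G.
\]
The first term on the right lies in \(R_{k+1}'\). The second lies in \(R_1'+\dots+R_k'\), by~\eqref{eq:congruence} and~\eqref{eq:multiples}.
\end{poc}

Thus \(Y'\), the sets \(Y_1,\dots,Y_{2r}\) and the rings \(R_1',\dots,R_{k+1}'\) satisfy the lemma for \(k+1\) and \(D\).
\end{proof}

We now apply Lemma~\ref{lem:doubling} with \(D=d\) and \(k=\lfloor\log_2 d\rfloor+2\), so that \(2^{k-1}>d\). Write \(Y=\{y_1,\dots,y_N\}\) and \(W=W(Y)\). The set \(Y\) and the rings \(R_1,\dots,R_k\) depend only on \(d\), and \(W\ge 2\) because \(k\ge 2\). Given \(n\), choose \(K=\lfloor n^{1/W}\rfloor+1\), and consider the linear form
\[
    z(y_1,\dots,y_N)=\sum_{i=1}^{N}K^{\wt(y_1)+\dots+\wt(y_{i-1})}\,y_i.
\]
It maps \(\Omega_K\) bijectively onto \(\{0,\dots,K^{W}-1\}\), and this interval contains \(\{1,\dots,n\}\).

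The polynomial \(f(z(y_1,\dots,y_N))\in\Z[Y]\) has degree at most \(d\). Each of its monomials involves at most \(d<2^{k-1}\) variables, so it avoids at least one of the disjoint sets \(Y_j\). Applying Lemma~\ref{lem:doubling} to each monomial, we obtain
\[
    f(z(y_1,\dots,y_N))=F_1+\dots+F_k\qquad\text{with } F_i\in R_i.
\]
Hence \(B=F_1(\Omega_K)\cup\dots\cup F_k(\Omega_K)\) is a \(k\)-basis of \(\{f(1),\dots,f(n)\}\) in \(\Z\). By Claim~\ref{claim:thin} and the bound \(K\le 2n^{1/W}\),
\[
    |B|\le (C_{R_1}+\dots+C_{R_k})K^{W-1}=O(n^{1-1/W}),
\]
where the implied constant depends only on \(d\). This gives the first assertion of Theorem~\ref{thm:powers} with \(c=1/W\). The assertion for \(f(T)=T^{d}\) then follows from Lemma~\ref{lem:signs}. \qed

\end{document}
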